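\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Zb}{{\mathbb Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A Lyapunov type theorem for projective varieties]
      {A Lyapunov type theorem for projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Kadison-Singer theorem, in the Lyapunov form given to it
by Akemann and Weaver, is one case of a theorem about arbitrary normal
projective varieties. Let $\alpha_1, \ldots, \alpha_m$ be nef classes on a
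variety of dimension $d$, with sum $\omega$, and suppose that $\omega^d > 0$
and $d\,\alpha_i\cdot\omega^{d-1} \leq \epsilon\,\omega^d$ for all $i$. Then
any combination $\sum t_i\alpha_i$ with $0 \leq t_i \leq 1$ agrees with some
subsum $\sum_{i \in S}\alpha_i$ to within $O(\sqrt{\epsilon})\,\omega$ in the
pseudoeffective order. The constant is absolute and the exponent is optimal.
Powers of an elliptic curve give back the theorem for positive matrices.
Toric varieties give a Kadison-Singer theorem for Minkowski sums of arbitrary
convex bodies, and closures of linear spaces give one for linear codes over
any field.
\end{abstract}

\maketitle

The solution of the Kadison-Singer problem by Marcus, Spielman, and
Srivastava \cite{MSS} led to the following theorem, whose first version is
due to Akemann and Weaver \cite{AW}:

\begin{theo}\label{matrix}
Let $A_1, \ldots, A_m$ be positive semidefinite matrices in $M_d(\Cb)$ with
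$\sum A_i \leq I$ and $\tr A_i \leq \epsilon$ for all $i$. Then for any
$t_1, \ldots, t_m \in [0,1]$ there is a set $S \subseteq \{1, \ldots, m\}$
such that
$$\left\|\sum_{i \in S} A_i - \sum_{i=1}^m t_iA_i\right\|
= O(\sqrt{\epsilon}).$$
\end{theo}

\noindent Here and below $\epsilon > 0$, and all implied constants are
absolute. Akemann and Weaver treated rank one matrices, with error
$O(\epsilon^{1/8})$, and proposed small trace as the right hypothesis in
general. Kyng, Luh, and Song \cite{KLS} obtained the exponent $1/2$. The
restriction on rank was removed by Cohen \cite{Co} and Br\"and\'en \cite{Br}
for partitions, and by Bownik \cite{Bo} for general coefficients. The case of
rank one and $t_i = \frac{1}{2}$ is already enough to settle the
Kadison-Singer problem.

Theorem \ref{matrix} is a Lyapunov type theorem in the sense of \cite{AA}:
under the map $t \mapsto \sum t_iA_i$, the vertices of the cube $[0,1]^m$
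have nearly the same image as the whole cube. Its force is that the error
depends on neither $d$ nor $m$. We ask what else, besides matrices, can be
rounded in this way.

Convex bodies are the first candidates. In the classical parallel between
positive matrices and convex bodies, addition corresponds to Minkowski
addition, order to inclusion, and determinant to volume. So suppose that
$K_1, \ldots, K_m$ are compact convex sets in $\Rb^d$ with sum $Z$, and that
each of them is small. Is some subsum close to $\frac{1}{2}Z$?

An example shows that it is not enough to assume $K_i \subseteq \epsilon Z$.
Let $m = 2n$, and index the coordinates of $\Rb^d$ by the $n$-element subsets
$T$ of $\{1, \ldots, m\}$. Let $K_i$ be the box whose side in direction $T$ is
$[-\frac{1}{n}, \frac{1}{n}]$ if $i \in T$ and $\{0\}$ otherwise. Then
$Z = [-1,1]^d$ and $K_i \subseteq \frac{1}{n}Z$. But for any $S$, either $S$
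or its complement contains some $T$, and in that direction
$\sum_{i \in S} K_i$ has either full width or no width at all.

What is needed is a trace. Since $\tr A$ is the derivative of
$\log\det(I + tA)$ at $t = 0$, we define
$$\tr_Z K = \frac{d}{dt}\log\vol(Z + tK)\Big|_{t = 0^+}.$$
These numbers behave as they should: when $Z = \sum K_i$, the traces of the
$K_i$ add up to $d$. We will prove that if each of them is at most
$\epsilon$, then every body $\sum t_iK_i$ with $0 \leq t_i \leq 1$ is
approximated by a subsum, up to translation, to within $O(\sqrt{\epsilon})Z$.
The method of \cite{MSS} does not carry over, because volume polynomials need
not be real rooted. For the unit disc $D$ and the unit ball $B$ in $\Rb^3$,
the polynomial $\vol(D + tB) = 2\pi t + \pi^2t^2 + \frac{4}{3}\pi t^3$ has
two nonreal roots.

Determinants and volumes are both intersection numbers, the former on abelian
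varieties and the latter on toric varieties. Our main result, Theorem
\ref{main}, says that the Lyapunov property holds on \emph{every} normal
projective variety. Nef classes play the part of positive matrices, the
pseudoeffective cone supplies the order, and the trace is the logarithmic
derivative of the top intersection number. The error is
$O(\sqrt{\epsilon})$, regardless of the variety, its dimension, its Picard
number, and the ground field. Theorem \ref{matrix} and the theorem on convex
bodies are two special cases. A third concerns linear codes: if no coordinate
lies in more than a fraction $\epsilon$ of the information sets, then one set
of coordinates carries a fraction $\frac{1}{2} + O(\sqrt{\epsilon})$ of the
weight of every nonzero codeword.

Outside the matrix setting, the closest earlier results are sparsification
theorems, in which most terms of a sum are discarded and the others are given
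weights. Reis and Rothvoss \cite{RR} showed that $O(d/\delta^2)$ weighted
segments approximate any zonotope to relative error $\delta$, by studying
volumes of Minkowski differences. Basu, Kothari, Meka, and Tudose \cite{BKMT}
obtained the same bound for binary codes, and Jambulapati, Lee, Liu, and
Sidford \cite{JLLS} had obtained it up to logarithmic factors for sums of
seminorms. These results stand to ours as the theorem of Batson, Spielman,
and Srivastava \cite{BSS} stands to \cite{MSS}, and the existence statements
in all of them follow from it (Corollary \ref{sparse}).

The proof has two parts. One is a rounding lemma of Karingula and Lovett
\cite{KL}, which they extracted from the proof of the Koml\'os conjecture by
Guo, Fang, and Lu \cite{GFL}. It produces signs from any probability
distribution that is nearly invariant under certain shifts. Akbas and Sra
\cite{AS} have already used the theorem of \cite{GFL} to reprove
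Kadison-Singer, building their distribution from a determinant by means of
matrix estimates. The other part, which is the new one, builds the
distribution with no estimates of that kind: its weights are the dimensions
of certain spaces of rational functions.

Our constants are far worse than those of \cite{MSS}, and we give no
efficient algorithm. Nor do we recover the theorem of \cite{Br} for general
hyperbolic polynomials.

\section{The main result}

We begin with linear algebra in a field. Let $k \subseteq F$ be fields. For a
finite-dimensional $k$-subspace $A \subseteq F$ and a nonzero $\phi \in F$,
put
$$\partial_\phi A = \dim(A + \phi A) - \dim A.$$
The subspaces $A + \phi A$ and $A \cap \phi^{-1}A$ have dimensions
$\dim A + \partial_\phi A$ and $\dim A - \partial_\phi A$. Passing to this
pair is a familiar move. It occurs in Castelnuovo's base point free pencil
trick (\cite{ACGH}, Chapter III) and in linear analogues of Kneser's theorem
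\cite{HLX}, and it parallels the passage to a maximum and a minimum in
\cite{KL}.

Given nonzero $\phi_1, \ldots, \phi_m \in F$, define a subspace $A_s$ for each
string $s$ of at most $m$ signs. The empty string gives $A$, and if $s$ has
length $i - 1$ then
$$A_{s,+} = A_s + \phi_iA_s, \qquad A_{s,-} = A_s \cap \phi_i^{-1}A_s.$$
Call a function $P$ on $\{-1,1\}^m$ \emph{increasing} if $P(s) \leq P(s')$
whenever $s \leq s'$ in every coordinate.

\begin{lemma}\label{tree}
If $A \neq 0$, then $P(s) = 2^{-m}\dim A_s/\dim A$ is an increasing
probability distribution on $\{-1,1\}^m$, and
$$0 \leq \Eb_P\, s_i \leq \frac{\partial_{\phi_i}A}{\dim A}
\qquad (1 \leq i \leq m).$$
\end{lemma}

\begin{proof}
Both operations preserve inclusions, and $A_{s,-} \subseteq A_{s,+}$. By
induction on length, $s \leq s'$ implies $A_s \subseteq A_{s'}$, so $P$ is
increasing. Also
\begin{equation}\label{mart}
\dim A_{s,+} + \dim A_{s,-} = 2\dim A_s.
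\end{equation}
Hence $P$ has total mass 1, and the probability of beginning with a given
string $s$ of length $i$ is $2^{-i}\dim A_s/\dim A$.

Let $s$ have length $j - 1$, let $\psi \in F$ be nonzero, and put
$B = A_s + \psi A_s$. Because $\psi$ commutes with $\phi_j$,
$$A_{s,+} + \psi A_{s,+} = B + \phi_jB \qquad\text{and}\qquad
A_{s,-} + \psi A_{s,-} \subseteq B \cap \phi_j^{-1}B.$$
The dimensions of the two right sides add up to $2\dim B$. Subtracting
\eqref{mart} gives
$$\partial_\psi A_{s,+} + \partial_\psi A_{s,-} \leq 2\,\partial_\psi A_s.$$
So the average of $\partial_\psi A_s$ over all strings of any fixed length is
at most $\partial_\psi A$. Taking $\psi = \phi_i$ and summing over strings of
length $i - 1$, we obtain
$$\Eb_P\, s_i = \sum_s \frac{\dim A_{s,+} - \dim A_{s,-}}{2^i\dim A}
= \sum_s \frac{\partial_{\phi_i}A_s}{2^{i-1}\dim A}
\leq \frac{\partial_{\phi_i}A}{\dim A},$$
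and every term in these sums is nonnegative.
\end{proof}

Next comes the rounding lemma (\cite{KL}, Lemma 1.4). For a finitely
supported probability distribution $Q$ on $\Rb^n$ and $u \in \Rb^n$, write
$$\Delta(Q,u) = \frac{1}{2}\sum_x |Q(x) - Q(x - u)|.$$
We include the short proof of Karingula and Lovett for the reader's
convenience.

\begin{lemma}\label{kl}
Let $Q$ have mean $\mu$, and suppose $\Delta(Q,6v_i) \leq \frac{1}{3}$ for
$1 \leq i \leq m$. Then there are signs $\sigma_i$ such that
$\mu + \sum\sigma_iv_i$ lies in the convex hull of the support of $Q$.
\end{lemma}

\begin{proof}
Induct on $m$, for all $n$ at once; the case $m = 0$ is trivial. Put
$v = v_m$ and define $Q'$ on $\Rb^n\times\{0,1\}$ by
$$Q'(x,0) = \tfrac{1}{2}\max_\pm Q(x \pm 3v), \qquad
Q'(x,1) = \tfrac{1}{2}\min_\pm Q(x \pm 3v).$$
This is a probability distribution with mean $(\mu,p)$, where
$p = \frac{1}{2}(1 - \Delta(Q,6v)) \geq \frac{1}{3}$. Sorting two pairs of
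numbers does not increase the $l^1$ distance between them, so
$\Delta(Q',(6v_i,0)) \leq \frac{1}{3}$ for $i < m$. By induction, some
distribution on the support of $Q'$ has mean
$(\mu + \sum_{i<m}\sigma_iv_i,\,p)$. Move its mass at each point $(x,0)$ to
one of the points $x \pm 3v$ in the support of $Q$. This changes the mean in
$\Rb^n$ by $av$, where $|a| \leq 3(1 - p) \leq 2$. The mass at the points
$(x,1)$ totals $p$ and may go to either of $x \pm 3v$, so it can be made to
contribute any vector $cv$ with $|c| \leq 1$. Choose $c$ so that
$a + c = \pm 1$.
\end{proof}

An increasing distribution with small mean is almost unaffected by reversing
one sign. After averaging some independent copies, it satisfies the
hypothesis of Lemma \ref{kl}.

\begin{lemma}\label{round}
Let $P$ be an increasing probability distribution on $\{-1,1\}^m$ whose mean
$b$ satisfies $b_i \leq 10^{-3}$ for all $i$. Then there is
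$\sigma \in \{-1,1\}^m$ such that both of the points $b \pm \sigma/192$ lie in
the convex hull of the support of $P$.
\end{lemma}

\begin{proof}
Fix $i$, and let $s^i$ be $s$ with its $i$th sign reversed. As $P$ is
increasing, the function $\min\{P(s),P(s^i)\}$ has total mass
$2P(s_i = -1) = 1 - b_i$. So $P$ is a mixture which gives weight $1 - b_i$ to
a distribution under which $s_i$ is a fair sign independent of the other
coordinates.

Let $U$ be the distribution of the sum of 64 independent samples from $P$.
Then $U$ is a mixture which gives weight $(1 - b_i)^{64}$ to a distribution
whose $i$th coordinate is a sum of 64 independent fair signs, independent of
the other coordinates. Shifting such a sum by 2 changes its distribution in
total variation by $\binom{64}{32}2^{-64} < 0.1$. Therefore
$$\Delta(U,2e_i) \leq 0.1 + 64b_i \leq 0.164.$$
The product $Q = U\times U$ on $\Rb^{2m}$ has mean $(64b,64b)$ and satisfies
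$\Delta(Q,(2e_i,-2e_i)) \leq 0.328$ for all $i$. Apply Lemma \ref{kl} with
$v_i = \frac{1}{3}(e_i,-e_i)$, and divide by 64.
\end{proof}

From now on $X$ is an irreducible normal projective variety of dimension
$d \geq 1$ over an algebraically closed field $k$. We recall some standard
terms; see \cite{Laz}. The real combinations of Cartier divisors, modulo
numerical equivalence, form a finite-dimensional space $N^1(X)$ which carries
a symmetric $d$-linear intersection product. The \emph{nef} cone is the
closure of the cone generated by the ample divisors. It is contained in the
\emph{pseudoeffective} cone, the closure of the cone generated by the
effective divisors. Write $\alpha \preceq \beta$ if $\beta - \alpha$ is
pseudoeffective, and $\pm\alpha \preceq \beta$ if both
$\alpha \preceq \beta$ and $-\alpha \preceq \beta$. For nef classes $\alpha$
and $\omega$ with $\omega^d > 0$, define
$$\tr_\omega\alpha = \frac{d\,\alpha\cdot\omega^{d-1}}{\omega^d}
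= \frac{d}{dt}\log\,(\omega + t\alpha)^d\Big|_{t=0}.$$
This is nonnegative and linear in $\alpha$. Also $\tr_\omega\omega = d$, and
$\tr_{c\omega}\alpha = c^{-1}\tr_\omega\alpha$ for $c > 0$.

\begin{prop}\label{signs}
Let $\alpha_1, \ldots, \alpha_m$ and $\beta$ be nef classes with
$\beta^d > 0$, and put $\tau_i = \tr_\beta\alpha_i$. Then there are signs
$\sigma_i$ such that
$$\pm\sum_{i=1}^m\sigma_i\alpha_i \preceq
2000\left(\beta + \sum_{i=1}^m\tau_i\alpha_i\right).$$
\end{prop}

\begin{proof}
Rational ample classes are dense in the nef cone, the $\tau_i$ are
continuous, the pseudoeffective cone is closed, and there are only finitely
many choices of signs. So we may assume that $\beta$ and the $\alpha_i$ are
rational and ample. Multiplying all of them by one large integer does not
change the $\tau_i$, and makes them classes of very ample divisors. If
$\tau_i > 1/2000$ then $\pm\alpha_i \preceq 2000\tau_i\alpha_i$, and the sign
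$\sigma_i$ can be chosen arbitrarily. Discarding these indices, we may assume
that $0 < \tau_i \leq 1/2000$ for all $i$.

Let $E$ be a very ample divisor of class $\beta$. For each $i$ choose two
linearly equivalent effective divisors $D_i$ and $D_i'$ of class $\alpha_i$
with no common component; two general hyperplane sections will do. Let
$\phi_i \in k(X)$ be a rational function with $\dv\phi_i = D_i' - D_i$. For a
Cartier divisor $G$, let $L(G) \cong H^0(X,\mathcal{O}(G))$ be the space
consisting of 0 and the rational functions $f$ with $\dv f + G \geq 0$. We
claim that for any subspace $B \subseteq L(G)$ and any $N \geq 1$,
\begin{equation}\label{pencil}
B + \phi_i^NB \subseteq L(G + ND_i), \qquad
B \cap \phi_i^{-N}B \subseteq L(G - ND_i).
\end{equation}
The first inclusion is immediate. For the second, suppose that $f \neq 0$ and
that $f$ and $\phi_i^Nf$ both lie in $L(G)$. Then $\dv f + G \geq 0$ and
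$\dv f + G \geq ND_i - ND_i'$. As $D_i$ and $D_i'$ have no common component,
it follows that $\dv f + G \geq ND_i$.

Now let $A = L(NE)$, with $N$ large. We estimate $\partial_{\phi_i^N}A$ in
much the same way as one proves Siu's inequality (\cite{Laz}, Theorem
2.2.15). The Euler characteristic $\chi(\mathcal{O}(NE + jD_i))$ is a
polynomial in $N$ and $j$ of degree $d$, with leading form
$(N\beta + j\alpha_i)^d/d!$. By Serre vanishing it equals $\dim L(NE + jD_i)$
for $j \in \{0,1\}$ and all large $N$. Thus $\dim A \sim N^d\beta^d/d!$, and
by \eqref{pencil},
$$\partial_{\phi_i}A \leq \dim L(NE + D_i) - \dim L(NE)
\sim \frac{N^{d-1}\,\alpha_i\cdot\beta^{d-1}}{(d-1)!}.$$
In the sum $A + \phi_iA + \cdots + \phi_i^NA$, each term after the first adds
at most $\partial_{\phi_i}A$ to the dimension. Hence
$\partial_{\phi_i^N}A \leq N\partial_{\phi_i}A$, and
$$\limsup_{N \to \infty}\frac{\partial_{\phi_i^N}A}{\dim A} \leq \tau_i.$$
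Fix $N$ so large that $A \neq 0$ and this ratio is at most $2\tau_i$ for
every $i$.

Apply Lemma \ref{tree} in the field $k(X)$ to $A$ and
$\phi_1^N, \ldots, \phi_m^N$. We get an increasing distribution $P$ whose
mean $b$ satisfies $0 \leq b_i \leq 2\tau_i \leq 10^{-3}$. By repeated use of
\eqref{pencil},
$$A_s \subseteq L\left(NE + N\sum s_iD_i\right)
\qquad (s \in \{-1,1\}^m).$$
If $P(s) > 0$ then $A_s \neq 0$, so the divisor on the right is linearly
equivalent to an effective one. Thus the support of $P$ lies in the convex
set $\{x \in \Rb^m : \beta + \sum x_i\alpha_i \succeq 0\}$. By Lemma
\ref{round} this set contains $b \pm \sigma/192$ for some signs $\sigma$,
which says that
$$\pm\sum\sigma_i\alpha_i \preceq 192\left(\beta + \sum b_i\alpha_i\right)
\preceq 192\beta + 384\sum\tau_i\alpha_i.\qedhere$$
\end{proof}

\begin{coro}\label{halve}
Let $\alpha_1, \ldots, \alpha_m$ and $\omega$ be nef, with $\omega^d > 0$ and
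$\tr_\omega\alpha_i \leq \epsilon$ for all $i$. Suppose that $\theta > 0$ and
that $J$ is a set of indices with
$\sum_{i \in J}\alpha_i \preceq \theta\omega$. Then there are signs such that
$$\pm\sum_{i \in J}\sigma_i\alpha_i \preceq
4000\sqrt{\theta\epsilon}\;\omega.$$
\end{coro}

\begin{proof}
Take $\beta = \sqrt{\theta\epsilon}\,\omega$ in Proposition \ref{signs}. Then
$\tau_i \leq \sqrt{\epsilon/\theta}$, so
$\sum_{i \in J}\tau_i\alpha_i \preceq \beta$.
\end{proof}

We pass from signs to general coefficients by rounding one binary digit at a
time, as in \cite{LSV}. For the rest of the paper, $C = 5000$.

\begin{theo}\label{main}
Let $\alpha_1, \ldots, \alpha_m$ and $\omega$ be nef classes on $X$, with
$\omega^d > 0$ and $\tr_\omega\alpha_i \leq \epsilon$ for all $i$. Let
$t_1, \ldots, t_m \in [0,1]$, and suppose that
$\sum t_i\alpha_i \preceq \theta\omega$ with $\theta > 0$. Then there is a set
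$S \subseteq \{1, \ldots, m\}$ such that
$$\pm\left(\sum_{i \in S}\alpha_i - \sum_{i=1}^m t_i\alpha_i\right)
\preceq \left(2C\sqrt{\theta\epsilon} + C^2\epsilon\right)\omega.$$
If $\sum\alpha_i \preceq \omega$, the right side can be replaced by
$3C\sqrt{\epsilon}\;\omega$.
\end{theo}

\begin{proof}
By approximating the $t_i$ from below and passing to a limit, we may assume
that they are multiples of $2^{-n}$ for some $n$. Put $t^{(n)} = t$ and
$\theta_n = \theta$. Suppose that for some $j \geq 1$ we have a point
$t^{(j)} \in [0,1]^m$ whose coordinates are multiples of $2^{-j}$, with
$\sum t_i^{(j)}\alpha_i \preceq \theta_j\omega$. Let $J$ be the set of indices
where the multiple is odd. Then
$\sum_{i \in J}\alpha_i \preceq 2^j\theta_j\omega$. Take the signs given by
Corollary \ref{halve}, and form $t^{(j-1)}$ by adding $2^{-j}\sigma_i$ to
$t_i^{(j)}$ for each $i \in J$. The new coordinates lie in $[0,1]$ and are
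multiples of $2^{1-j}$. With
$\theta_{j-1} = \theta_j + 4000\sqrt{2^{-j}\theta_j\epsilon}$, we have
$$\pm\sum\left(t_i^{(j-1)} - t_i^{(j)}\right)\alpha_i
\preceq (\theta_{j-1} - \theta_j)\,\omega.$$
In particular $\sum t_i^{(j-1)}\alpha_i \preceq \theta_{j-1}\omega$, and we can
continue.

The point $t^{(0)}$ is the characteristic function of a set $S$, and the total
error is at most $(\theta_0 - \theta)\omega$. Since
$\sqrt{\theta_{j-1}} \leq \sqrt{\theta_j} + 2000\sqrt{2^{-j}\epsilon}$ and
$2000\sum_{j \geq 1}2^{-j/2} < C$, we get
$\sqrt{\theta_0} \leq \sqrt{\theta} + C\sqrt{\epsilon}$. This proves the first
assertion. The second follows by taking $\theta = 1$ if
$C\sqrt{\epsilon} \leq 1$, and otherwise it holds for every $S$.
\end{proof}

Repeated halving also gives partitions into many parts, with a bound of the
same shape as in \cite{MSS}.

\begin{coro}\label{parts}
Let $\alpha_1, \ldots, \alpha_m$ be nef classes with sum $\omega$, where
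$\omega^d > 0$ and $\tr_\omega\alpha_i \leq \epsilon$ for all $i$. Let $r$ be
a power of $2$. Then $\{1, \ldots, m\}$ can be partitioned into $r$ sets, each
of which satisfies
$$\pm\left(r\sum_{i \in S}\alpha_i - \omega\right) \preceq
\left((1 + C\sqrt{r\epsilon})^2 - 1\right)\omega.$$
\end{coro}

\begin{proof}
Suppose we have $2^j$ sets, each satisfying
$\pm(2^j\sum_{i \in S}\alpha_i - \omega) \preceq (\theta_j - 1)\omega$; we
start with $\theta_0 = 1$. Split each set according to the signs of Corollary
\ref{halve}, taking $\theta = 2^{-j}\theta_j$. The new sets satisfy the
corresponding bound with
$\theta_{j+1} = \theta_j + 4000\sqrt{2^j\theta_j\epsilon}$. So
$\sqrt{\theta_{j+1}} \leq \sqrt{\theta_j} + 2000\sqrt{2^j\epsilon}$, and
summing gives $\sqrt{\theta_j} \leq 1 + C\sqrt{2^j\epsilon}$.
\end{proof}

If weights are allowed, no hypothesis on the traces is needed.

\begin{coro}\label{sparse}
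Let $\alpha_1, \ldots, \alpha_m$ be nef classes with sum $\omega$, where
$\omega^d > 0$, and let $0 < \delta < 1$. Then there are weights $w_i \geq 0$,
only $O(d/\delta^2)$ of them nonzero, such that
$\pm(\sum w_i\alpha_i - \omega) \preceq \delta\omega$.
\end{coro}

\begin{proof}
Let $r \geq m$ be a power of 2 and put $M = r(3C/\delta)^2$. Cut $\alpha_i$
into $\lfloor M\tr_\omega\alpha_i\rfloor + 1$ equal pieces. There are at most
$Md + m$ pieces in all, each of trace at most $1/M$. Corollary \ref{parts}
divides them into $r$ sets, with error $(1 + \delta/3)^2 - 1 \leq \delta$. The
smallest of these sets has at most $(3C/\delta)^2d + 1$ members.
\end{proof}

\section{Matrices and convex bodies}

To recover Theorem \ref{matrix}, let $X = \Cb^d/\Zb[\sqrt{-1}]^d$, the $d$th
power of an elliptic curve. We use the following classical facts
(\cite{BL}, Chapters 2--4). By the Appell-Humbert theorem, the numerical
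classes of divisors on $X$ are the Hermitian $d\times d$ matrices with
entries in $\Zb[\sqrt{-1}]$, so $N^1(X)$ is the space of all Hermitian
matrices. A divisor is ample if and only if its matrix is positive definite,
and the matrix of an effective divisor is positive semidefinite. The top
self-intersection of the class $H$ is $d!\det H$.

It follows that the nef and pseudoeffective cones both equal the cone of
positive semidefinite matrices, and that $\tr_I A$ is the usual trace. So
Theorem \ref{main} with $\omega = I$ is Theorem \ref{matrix}. Nothing in
Section 1 depends on \cite{MSS}, so this is also a new solution of the
Kadison-Singer problem.

We turn to convex bodies. The support function of a nonempty compact convex
set $K \subseteq \Rb^d$ is $h_K(x) = \max_{y \in K}\langle y,x\rangle$. It is
additive under Minkowski sums, and $K \subseteq L$ if and only if
$h_K \leq h_L$. The trace $\tr_Z K$ defined in the introduction is
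$d\,V(K,Z,\ldots,Z)/\vol Z$, where $V$ is the mixed volume, so it is
continuous in $K$ and $Z$ as long as $\vol Z > 0$.

\begin{theo}\label{bodies}
Let $K_1, \ldots, K_m$ and $Z$ be nonempty compact convex sets in $\Rb^d$ such
that $\vol Z > 0$, $\sum K_i \subseteq Z$, and $\tr_Z K_i \leq \epsilon$ for
all $i$. Let $t_1, \ldots, t_m \in [0,1]$. Then there are a set
$S \subseteq \{1, \ldots, m\}$ and vectors $z, z'$ such that
\begin{align*}
z + \sum_{i \in S}K_i &\subseteq \sum_{i=1}^m t_iK_i + 3C\sqrt{\epsilon}\,Z,\\
z' + \sum_{i=1}^m t_iK_i &\subseteq \sum_{i \in S}K_i + 3C\sqrt{\epsilon}\,Z.
\end{align*}
If all the sets are symmetric about the origin, we can take $z = z' = 0$.
\end{theo}

\begin{proof}
First suppose that all the sets are rational polytopes. Let $\Sigma$ be the
normal fan of $Z + \sum K_i$, and let $X$ be the corresponding complex toric
variety, which is normal and projective. We use the standard dictionary
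(\cite{CLS}, Chapters 4, 6, and 13). The space $N^1(X)$ consists of the
functions on $\Rb^d$ that are linear on each cone of $\Sigma$, modulo globally
linear functions. A support function $h_K$ of this kind is nef, with top
self-intersection $d!\vol K$. The class of $h$ is pseudoeffective if and only
if there is a vector $z$ with $\langle z,x\rangle \leq h(x)$ for all $x$.

Put $\alpha_i = [h_{K_i}]$ and $\omega = [h_Z]$. Then
$\sum\alpha_i \preceq \omega$ and $\tr_\omega\alpha_i = \tr_Z K_i$. Moreover
$[h_K] \preceq [h_L]$ says exactly that a translate of $K$ lies in $L$. So
the two inclusions are the conclusion of Theorem \ref{main}.

In general, approximate the $K_i$ and $Z$ by rational polytopes. We can
preserve the inclusion $\sum K_i \subseteq Z$ by replacing the approximation
to $Z$ with its convex hull together with the approximating sum. The traces
converge, some set $S$ occurs infinitely often, and the vectors $z$ and $z'$
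stay bounded. The inclusions therefore pass to the limit. In the symmetric
case, averaging each inclusion with its reflection removes the translation.
\end{proof}

Corollary \ref{parts} passes to convex bodies by the same limit, and
Corollary \ref{sparse} follows from it as before. When the $K_i$ are
segments, their sum is the range of an atomic vector measure. In this case
Theorem \ref{bodies} says that if the atoms have small trace, then the
measure can be restricted so as to shrink its \emph{entire range} by any
prescribed factor, up to a translation and a small error.

\section{Infinite dimensions}

Support functions of symmetric sets are the same thing as seminorms, so
Theorem \ref{bodies} is a rounding theorem for arbitrary seminorms. As its
constant does not involve $d$ or $m$, it has infinite-dimensional
consequences. The trace is especially simple when $Z = [-1,1]^d$. Adding up
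the contributions of the $2d$ facets gives
\begin{equation}\label{cube}
\tr_Z K = \sum_{j=1}^d h_K(e_j)
\end{equation}
for symmetric $K$. Since $h_Z$ is the $l^1$ norm, we get a counterpart of
Theorem \ref{matrix} in which positive quadratic forms on $l^2$ are replaced
by seminorms on real $l^1$.

\begin{theo}\label{ellone}
Let $(N_i)$ be a sequence of seminorms on $l^1$ such that
$\sum_i N_i(x) \leq \|x\|_1$ for all $x$ and $\sum_j N_i(e_j) \leq \epsilon$
for all $i$. Let $t_i \in [0,1]$ for each $i$. Then there is a set
$S \subseteq \Nb$ such that for all $x \in l^1$,
$$\left|\sum_{i \in S}N_i(x) - \sum_{i=1}^\infty t_iN_i(x)\right|
\leq 3C\sqrt{\epsilon}\,\|x\|_1.$$
\end{theo}

\begin{proof}
The restrictions of $N_1, \ldots, N_n$ to the first $n$ coordinates are the
support functions of symmetric sets whose sum lies in $[-1,1]^n$. By
\eqref{cube} and Theorem \ref{bodies}, there is a set
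$S_n \subseteq \{1, \ldots, n\}$ that gives the desired bound for these
restrictions. Pass to a subsequence along which the characteristic functions
of the $S_n$ converge pointwise, to that of $S$, say. For finitely supported
$x$ the bound follows by dominated convergence. Both sums are Lipschitz
functions of $x$, so it holds on all of $l^1$.
\end{proof}

\section{Linear codes}

Our last example is a variety of a different kind. Let $F$ be any field and
let $V \subseteq F^m$ be a subspace of dimension $d \geq 1$. An
\emph{information set} is a set $I$ of $d$ coordinates such that the
projection $V \to F^I$ is bijective. The weight $|x|$ of a vector is the
number of its nonzero coordinates.

\begin{theo}\label{codes}
Suppose that each coordinate belongs to at most a fraction $\epsilon$ of the
information sets of $V$, and let $t_1, \ldots, t_m \in [0,1]$. Then there is a
set $S \subseteq \{1, \ldots, m\}$ such that for every $x \in V$,
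$$\left|\,\#\{i \in S : x_i \neq 0\} - \sum_{i:\,x_i \neq 0}t_i\,\right|
\leq 3C\sqrt{\epsilon}\,|x|.$$
\end{theo}

\begin{proof}
Extending scalars does not change the information sets, so we may assume that
$F$ is algebraically closed. Let $X$ be the normalization of the closure of
$V$ in $(\Pb^1)^m$; this closure was studied in \cite{AB}. Then $V$ is an open
subset of $X$. Let $\alpha_i$ be the pullback of the class of a point under
the $i$th projection $X \to \Pb^1$. Each $\alpha_i$ is nef, and
$\omega = \sum\alpha_i$ is ample because $X \to (\Pb^1)^m$ is finite.

An intersection product in which some $\alpha_i$ is repeated vanishes. For a
set $I$ of $d$ coordinates, $\prod_{i \in I}\alpha_i$ is the degree of the
map $X \to (\Pb^1)^I$. This map is birational if $I$ is an information set,
and is not dominant otherwise. Hence
$$\left(\sum w_i\alpha_i\right)^d = d!\sum_I\prod_{i \in I}w_i,$$
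summed over the information sets. Taking the logarithmic derivative, we see
that $\tr_\omega\alpha_i$ is the fraction of information sets that contain
$i$. So Theorem \ref{main} applies.

It remains to show that if $\xi = \sum w_i\alpha_i$ is pseudoeffective, then
$\sum_{i:\,x_i \neq 0}w_i \geq 0$ for each $x \in V$. For $y \in V$, the map
$t \mapsto y + tx$ extends to a morphism $\gamma_y: \Pb^1 \to X$. The degree
of $\gamma_y^*\alpha_i$ is 1 if $x_i \neq 0$, and 0 if $x_i = 0$. For
$\delta > 0$ the class $\xi + \delta\omega$ lies in the interior of the
pseudoeffective cone, so it is a positive combination of finitely many
effective Cartier divisors. Choose $y$ outside their supports. Then
$$\sum_{i:\,x_i \neq 0}(w_i + \delta) = \deg\gamma_y^*(\xi + \delta\omega)
\geq 0.$$
Now let $\delta \to 0$.
\end{proof}

If the automorphism group of the code is transitive on coordinates, as it is
for cyclic and Reed-Muller codes, then the hypothesis holds with
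$\epsilon = d/m$.

(One might hope that it would be enough for the coordinates to split into $n$
information sets, with $n$ large. It is not, as we can see from a tree
construction of Pach, Tardos, and T\'oth \cite{PTT}. Take the rooted $n$-ary
tree of depth $3n$. Use one coordinate for each edge, and $n$ more for each
leaf. Let $V$ be spanned by the characteristic functions of two kinds of
sets: the $n$ edges from an internal vertex to its children, and the path
from the root to a leaf together with the $n$ coordinates of that leaf. For
each $j$, the $j$th child edges and the $j$th leaf coordinates form an
information set. But any $S$ either misses a set of the first kind entirely,
or contains a whole path and hence at least three quarters of a set of the
second kind.)

Finally, the order $\sqrt{\epsilon}$ is optimal for matrices, for convex
bodies, and for codes, and the same example serves for all three. To each
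edge $\{u,v\}$ of the complete graph on $n$ vertices, $n$ even, attach the
linear form $x_u - x_v$ on the vectors modulo constants. Its square is a
positive quadratic form, its absolute value is a seminorm, and together these
forms define a code. In each case symmetry shows that the trace of an edge,
relative to the sum over all edges, is $2/n$. In each case, too, evaluating at
the characteristic function of a vertex set $A$ counts the edges of the cut
$\delta A$.

Now give the edges any signs $\sigma$. We use the argument of Erd\H{o}s and
Spencer \cite{ES}. If $A$ is a uniformly random subset of the first half of
the vertices, then $\Eb\,|\sum_{u \in A}\sigma_{uv}| \geq c\sqrt{n}$ for each
$v$ in the second half, with $c > 0$ absolute. So there are such a set $A$,
and a subset $B$ of the second half, for which the sum $\sigma(A,B)$ of the
signs between them has absolute value at least $cn^{3/2}/4$. Since
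$$2\sigma(A,B) = \sigma(\delta A) + \sigma(\delta B)
- \sigma(\delta(A \cup B)),$$
some cut has imbalance at least $cn^{3/2}/6$. No cut has more than $n^2/4$
edges, so for $t_i = \frac{1}{2}$ every choice of $S$ has relative error at
least a constant times $n^{-1/2}$.

\end{document}
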